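# THREE-TERM ASYMPTOTICS FOR LARGE QUANTUM DOTS IN MODERATE MAGNETIC FIELDS

Claude

*Autonomous unpublished manuscript*

**Abstract:** We consider $N$ electrons in the plane with Coulomb repulsion, a confining potential $Nv$ and a homogeneous magnetic field $B$. Lieb, Solovej and Yngvason proved that magnetic Thomas-Fermi (MTF) theory gives the ground state energy, which is of order $N^2$, up to $O(N^{5/3})$. They expected the true error to be of order $N^{3/2}$. We determine the next *two* terms, uniformly for $0\le B\le N^{3/4+\epsilon_0}$, for a class of potentials that includes all parabolic ones. The first is the Dirac exchange energy, of order $N^{3/2}$. The second is $-N^{5/4}\mathcal G(B/N^{3/4})$, where $\mathcal G$ is an explicit positive series of Bessel functions. It is the electrostatic energy gained when the cyclotron motion smooths the steps of the MTF density. The smoothing is also established for the true ground state density.

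## I. INTRODUCTION

The electron density of a large quantum dot in a magnetic field is commonly pictured as a staircase, with one step for each occupied Landau level. This picture comes from the self-consistent model of McEuen *et al.* [2], also called MTF theory. An electron in a high Landau level, however, is spread over a cyclotron orbit, and the orbit can be as wide as the steps. We compute the effect of this on the ground state.

We first recall what is known. Lieb, Solovej and Yngvason [1] showed that MTF theory is exact to leading order at high density, uniformly in $B$, with an error $O(N^{5/3})$. To our knowledge this bound has not been improved. Leading order results for related models are in [3,4]. The next term is known for classical point charges [5]. The exchange term is known for atoms [6-8], and correlation energies are known for Fermi gases on a torus without a field (see [9], and [10] for two dimensions). Formal expansions for large dots appear in [11].

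For one particle in a given smooth potential, Ivrii [12] obtained pointwise spectral asymptotics and exchange integrals in a magnetic field, including corrections from cyclotron loops. The shape of the density steps of noninteracting fermions is computed in [13,14], and the Bessel form factor of a high Landau level is standard in physics [15].

We use the model and the units of [1]. On $\bigwedge^N L^2(\mathbb R^2;\mathbb C^2)$ let

$$H_N=\sum_{j=1}^N\big(H^{(j)}_{\rm kin}+Nv(x_j)\big)+\sum_{i<j}|x_i-x_j|^{-1},\qquad H_{\rm kin}=\tfrac12(i\nabla-\mathbf A)^2+\gamma BS_3-\tfrac12(1-|\gamma|)B .\tag{1.1}$$

Here $\mathbf A=\frac B2(-x^2,x^1)$, $S_3$ has eigenvalues $s=\pm\frac12$, and $\gamma\in\mathbb R$ is fixed. Let $E^{\rm Q}$ be the ground state energy and $\rho^{\rm Q}$ the density of any ground state. Let $E^{\rm MTF}$ and $\rho^{\rm MTF}$ be the minimum and the minimizer, for $\rho\ge0$ and $\int\rho=N$, of

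$$\int j_B(\rho)+N\int v\rho+D(\rho),\qquad D(\rho)=\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\,dx\,dy .$$

The function $j_B(\rho)$ is the energy per area obtained by filling the levels of $H_{\rm kin}$ from below, each spin-resolved level holding the density $B/2\pi$.

For $B=0$ one has $j_0(\rho)=\frac\pi2\rho^2$. The minimum is then $N^2E^{\rm TF}$ and the minimizer is $N\sigma$, where $\int\sigma=1$ and ([1], Theorems 2.1 and 2.2)

$$\pi\sigma=u_+,\qquad u=\mu-v-\sigma*|x|^{-1}\tag{1.2}$$

for some constant $\mu$. We put $\Omega=\{u>0\}$.

We assume that $v\in C^3$ is nonnegative, polynomially bounded and tends to infinity. Then $u\in C^1(\mathbb R^2)\cap C^2(\Omega)$, as shown in Section II. We also assume:

**(ND)** *$\nabla u\ne0$ on $\{u=0\}$, and the critical points of $u$ in $\Omega$ are nondegenerate.*

The Appendix proves (ND) for every positive definite quadratic form $v$. Define

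$$b=BN^{-3/4},\qquad c_k=(-1)^k\cos(\pi k\gamma),\qquad \Lambda=2\pi\sqrt{2u}\,|\nabla u|,\qquad E^{\rm D}=\frac43\sqrt{\frac2\pi}\int\sigma^{3/2},$$

$$\mathcal G(b)=\frac{b^3}{4\pi^4}\sum_{k=1}^\infty\frac{c_k^2}{k^3}\int_\Omega\frac{1-J_0\big(k\Lambda(x)/b^2\big)^2}{|\nabla u(x)|}\,dx,\qquad \mathcal G(0)=0,\tag{1.3}$$

where $J_0$ is the Bessel function.

**1.1 THEOREM (Three terms of the energy).** *There is a numerical constant $\epsilon_0>0$ such that, uniformly for $0\le B\le N^{3/4+\epsilon_0}$,*

$$E^{\rm Q}=E^{\rm MTF}-N^{3/2}E^{\rm D}-N^{5/4}\,\mathcal G(BN^{-3/4})+O(N^{5/4-1/100}).\tag{1.4}$$

**1.2 THEOREM (Oscillations of the density).** *Fix an integer $k\ge1$ and $\psi\in C^1_c(\Omega)$. Uniformly for $N^{-\epsilon_0}\le b\le N^{\epsilon_0}$,*

$$\frac1B\int\psi\,(\rho^{\rm Q}-N\sigma)\sin\frac{2\pi kNu}{B}=\frac{c_k}{2\pi^2k}\int\psi\,J_0(k\Lambda/b^2)+O(N^{-1/200}).\tag{1.5}$$

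*The same formula holds for $\rho^{\rm MTF}$ with $J_0$ replaced by $1$.*

**1.3 COROLLARY (Landau-Pauli term).** *Uniformly for $0\le B\le N^{3/4+\epsilon_0}$,*

$$E^{\rm Q}=N^2E^{\rm TF}-\tfrac12(1-|\gamma|)NB-N^{3/2}E^{\rm D}+\frac{1-3\gamma^2}{24\pi}|\Omega|B^2+O\big(N^{5/4-1/100}+B^{5/2}N^{-1/2}\big).$$

Some remarks are in order. Since $c_1$ and $c_2$ cannot both vanish, $\mathcal G(b)>0$ for all $b>0$. Hence $N^{5/4}$ is the exact order of the largest error of MTF theory with exchange in our range of fields. One has $\mathcal G(b)=O(b^3)$ for small $b$ and $\mathcal G(b)=O(b^{-1}\log b)$ for large $b$.

The scale $N^{3/4}$ has a simple meaning. The staircase has local period $B/(N|\nabla u|)$, and the cyclotron radius at the Fermi level is $\sqrt{2Nu}/B$. The radius divided by the period is $\Lambda/(2\pi b^2)$.

We assume more about $v$ than [1] does, and we do not treat $B>N^{3/4+\epsilon_0}$.

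The proof is organized as follows. Section II fixes the scales and describes the limited regularity of $u$. Section III compares the one-particle operator with crossed constant fields, the model also used in [12], and writes the contribution of small energy scales as a divergence. Section IV computes the eigenvalue sum, the direct energy and the exchange energy. Section V contains a correlation inequality accurate to $o(N^{5/4})$. Section VI combines these results.

## II. THE SCALED PROBLEM AND THE TF POTENTIAL

Put $h=N^{-1/2}$ and $\beta=B/N$, and assume $\beta\le h^{1/2-\epsilon}$ with $\epsilon=2\epsilon_0$. For $\beta=0$ all formulas are read as limits. We take $h$ small.

We write $a\prec a'$, or $a=O_\prec(a')$, if $|a|\le Ch^{-n\epsilon}a'$. Here $n$ is a numerical constant, while $C$ may depend on $v,\gamma,\epsilon$. Logarithms of $h$ are thus $\prec1$. The notation is used finitely many times, and $\epsilon$ is chosen small at the end. We need four energy scales, in increasing order:

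$$\theta=h^{0.78},\qquad\delta_2=h^{0.56},\qquad\delta_0=h^{1/2-2\epsilon},\qquad\delta_1=h^{0.47}.$$

Let $T=N^{-1}H_{\rm kin}+\frac12(1-|\gamma|)\beta$. Its levels are $\varepsilon_{ns}=\beta(n+\frac12+\gamma s)$. Then $e^{\rm Q}=N^{-2}E^{\rm Q}+\frac12(1-|\gamma|)\beta$ is the lowest eigenvalue of

$$h^2\sum_j\big(T_j+v(x_j)\big)+h^4\sum_{i<j}|x_i-x_j|^{-1}.$$

Define $e^{\rm MTF}$ from $E^{\rm MTF}$ in the same way. In these units the error allowed in (1.4) is $O(h^{1.52})$.

For a one-particle operator $A$ let $\tau(A)=h^2\,{\rm Tr}A$ and $\rho_A(x)=h^2\,{\rm tr}_{\mathbb C^2}A(x,x)$. If $\int\rho=1$, then (1.2) gives

$$\int v\rho+D(\rho)=e_0-\int u\rho+D(\rho-\sigma),\qquad e_0=\mu-D(\sigma).\tag{2.1}$$

By (1.2), $\sigma$ is bounded and has compact support. By the Calderón-Zygmund inequality, convolution with $|x|^{-1}$ maps compactly supported $W^{j,p}$ functions into $W^{j+1,p}_{\rm loc}$ for $1<p<\infty$. Using this twice gives $u\in W^{2,p}_{\rm loc}$ for all $p<\infty$, so $u\in C^{1,1-\epsilon}_{\rm loc}$. A third, localized application gives $u\in C^2(\Omega)$.

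The density $\sigma$ has a kink on the compact $C^1$ curve $\Sigma=\{u=0\}$, so we regularize $u$. Choose $0<c<1$ such that $\nabla u\neq0$ on $\{|u|\le10c\}$, and let $\Omega_1=\{u>-6c\}$. Let $u_h$ be the convolution of $u$ with a radial mollifier of radius $h$. Take a smooth nondecreasing $\Upsilon(t)\ge t$ that equals $t$ for $t\ge-8c$ and $-9c$ for $t\le-10c$. Set

$$U=\Upsilon(u_h),\qquad q=|\nabla U|,\qquad w=1+\big({\rm dist}(\cdot,\Sigma)+h\big)^{-1},\qquad H=T-U,\qquad P=1(H<0).$$

**2.1 LEMMA (The regularized potential).** *$U$ is constant outside a fixed disc, $q\le C$, and $(u-U)_+\prec h^2$. On $\Omega_1$ one has $U-u\prec h^2$ and $\nabla U-\nabla u\prec h$. Everywhere,*

$$\nabla^2U\prec1,\qquad\nabla^3U\prec w,\qquad\nabla^2U(x+\xi)-\nabla^2U(x)\prec w(x)|\xi| .\tag{2.2}$$

*For $\eta\ge h^{1/2}$ the set $\{q\le\eta\}\cap\Omega_1$ has area at most $C\eta^2$. For small $\eta$, $w\le C$ on this set.*

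*Proof:* The first two sentences and the bound on $\nabla^2U$ follow from $u\in W^{2,p}_{\rm loc}$ with $p$ large. The last two sentences then follow from (ND).

The distribution $\pi\nabla^2\sigma$ is the sum of $1_\Omega\nabla^2u\in L^p$ and a measure with bounded density on $\Sigma$. Apart from a locally bounded term due to $v$, $\nabla^3u_h$ is the convolution of $\nabla^2\sigma$ with a kernel that is $O((|x|+h)^{-2})$. This gives $\nabla^3U\prec w$.

The last bound in (2.2) follows from the second if $2|\xi|\le{\rm dist}(x,\Sigma)+h$, and from the first otherwise. **Q.E.D.**

We also need a decomposition in energy. Fix a smooth nonincreasing $f^\circ$ that equals $1$ on $(-\infty,-1]$, with $f^\circ-\frac12$ odd. For $|\lambda|\le3\theta$ put

$$f_\lambda(E)=f^\circ\big((E-\lambda)/\theta\big),\qquad f_*(E)=Ef_0(E).$$

Fix an even $\phi\in C_c^\infty(-1,1)$ with $\int\phi=1$ and $\int E^2\phi=0$. Write $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$ and $f^\delta=f*\phi_\delta$.

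For $\theta\le\delta\le1$ let $\mathcal C_\delta$ be the class of functions supported in $[-C\delta,C\delta]\cap(-\infty,c]$ with $|g^{(j)}|\le C_j\delta^{-j}$. We call $g$ a *piece of scale $\delta$* if $g=\delta^2g_1''$ with $g_1\in\mathcal C_\delta$.

For $\theta\le\delta\le\delta'\le2\delta\le c/5$, the difference $f_\lambda^\delta-f_\lambda^{\delta'}$ is a piece of scale $\delta$. Indeed, the moments of $\phi_\delta-\phi_{\delta'}$ up to order three vanish. This function is therefore $\delta^4(\psi_\delta)''''$ with $\psi$ of compact support, and we may take $g_1=\delta^2f_\lambda''*\psi_\delta$. In the same way $f_\lambda-f_\lambda^\theta$ is a piece of scale $\theta$. For $f_*$ the corresponding differences are $\delta$ times a piece.

Thus $f-f^{\delta}$ is a sum of $O(|\log h|)$ such terms with scales at most $\delta$. Likewise $f^\delta-f^{c/10}$ is such a sum with scales at least $\delta$. Finally, $f^{c/10}$ is the sum of an element of $\mathcal C_1$ and a *left tail*, supported in $E\le-\sup U-2$ and bounded by $C|E|$. The left tail vanishes on the spectrum of $H$.

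## III. THE ONE-PARTICLE OPERATOR: LOCAL ESTIMATES

Fix a spin $s$ and a vector $y\in\mathbb R^2$. Put $W_x(\xi)=U(x)-U(x+\xi)$ and

$$\Phi_g(E,x)=h^2\,g(T_s+W_x-E)(hy,0).$$

Brackets denote evaluation at $E=U(x)$ after any differentiation, so $[\Phi_g](x)=\Phi_g(U(x),x)$. By a magnetic translation, $[\Phi_g](x)$ equals $h^2g(H_s)(x+hy,x)$ up to a phase independent of $g$. Taking $y=0$ and summing over $s$ gives $\rho_g:=\rho_{g(H)}$.

Replacing $W_x$ by $0$ defines the *frozen* quantities $\Phi^0_g$ and $\rho_g^0$. Replacing it by $-\nabla U(x)\cdot\xi$ defines $\rho^1_g$. For a given scale $\delta$ we abbreviate

$$m=\delta+\delta_0,\qquad r=h/\delta .$$

**3.1 LEMMA (Kernel bounds).** *Let $g\in\mathcal C_\delta$. Uniformly in $x$ and $y$,*

$$\rho_{1(|H|\le C\delta)}\le C'm,\qquad |[\Phi_g]|+|[\Phi^0_g]|\le Cm,\qquad[\Phi_g]-[\Phi^0_g]\prec m(qr+r^2)/\delta .\tag{3.1}$$

*If $|y|\le1/\delta$, then*

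$$[\nabla_x\Phi_g]\prec mr/\delta,\qquad[\nabla^2_x\Phi_g]\prec m\,(r^2/\delta^2+wr/\delta).\tag{3.2}$$

*If $\delta\ge\delta_2$, then*

$$\rho_g-\rho^1_g\prec mr^2/\delta .\tag{3.3}$$

*Proof:* Let $|z|\le C$ and $0<\nu=|{\rm Im}\,z|\le1$. Let $G_z$ be $h(H_s-z)^{-1}$ applied to the Dirac mass at $x$. Define $G^0_z$ and $G^1_z$ in the same way, with $U$ replaced by its Taylor polynomial at $x$ of degree $0$ or $1$. These vectors lie in $L^2$, because point evaluation is continuous on the operator domains.

Let $\vartheta$ be real, bounded, Lipschitz and zero near $x$. Put $a=\|h(i\nabla-\mathbf A)\vartheta G_z\|$ and $a'=h\||\nabla\vartheta|G_z\|$. The real and imaginary parts of $\langle\vartheta^2G_z,(H_s-z)G_z\rangle=0$ give

$$a^2\le a'^2+C\|\vartheta G_z\|^2,\qquad\nu\|\vartheta G_z\|^2\le aa' .$$

Hence $\|\vartheta G_z\|\le Ca'/\nu$. Letting $\vartheta$ increase to $|\cdot-x|^j$, we obtain

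$$\big\||\cdot-x|^jG_z\big\|\le C(h/\nu)^j\|G_z\|,\qquad j=1,2.\tag{3.4}$$

The same holds for $G_z^0$.

Summation over Landau levels gives $\|G^0_z\|^2\le C(\nu+\beta)/\nu^2$. The resolvent identity and (3.4) give

$$\|G_z\|\le(1+Ch\nu^{-2})\|G^0_z\|,\qquad\|G^1_z\|\prec(1+h^2\nu^{-3})\|G_z\| .$$

So $\nu^2\|G_z\|^2\le C\nu$ for $\nu\ge\delta_0$. By the spectral theorem $\nu^2\|G_z\|^2$ increases with $\nu$. Therefore $\|G_z\|^2\le C(\nu+\delta_0)/\nu^2$ for all $\nu$. Taking $z=i\delta$ proves the first bound in (3.1), and the Schwarz inequality then gives the second.

For the other bounds we use the Helffer-Sjöstrand formula [16],

$$g(H)=\pi^{-1}\int\bar\partial\tilde g(z)\,(H-z)^{-1}d^2z .$$

The extension $\tilde g$ can be chosen with support in $\nu\le\delta$ and with $\int|\bar\partial\tilde g|\nu^{-j}\le C_j\delta^{1-j}$ for all $j\ge0$.

Let $G'$ be the vector defined like $G$, but at $x+hy$. The two differences of resolvent kernels are $\langle G'_{\bar z},V_0G^0_z\rangle$ and $\langle G^1_{\bar z},V_1G_z\rangle$. At distance $|\xi|$ from $x$, the Taylor remainders satisfy $V_0\prec q|\xi|+|\xi|^2$ and $V_1\prec|\xi|^2$. With (3.4) this proves the last bound in (3.1), and (3.3).

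Differentiating the resolvent in $x$ produces the terms

$$\langle G'_{\bar z},W'G_z\rangle,\qquad\langle G'_{\bar z},W''G_z\rangle,\qquad\langle W'G'_{\bar z},(H_s-z)^{-1}W'G_z\rangle .$$

Here $W'\prec|\xi|$ and $W''\prec w(x)|\xi|$ by (2.2). Since $h|y|\le h/\nu$, (3.4) also holds for $G'$. This proves (3.2). **Q.E.D.**

The spectrum of $H$ in $(-\infty,c]$ is discrete. Agmon's estimate gives $\|e^{c'{\rm dist}(\cdot,\{u\ge-3c\})/h}\psi\|\le C$ for the corresponding normalized eigenfunctions. Each of them therefore has at least half its mass in $\{u>-4c\}$, where $\rho_{1(H\le c)}\le C$. Consequently

$$\tau\big(1(H\le c)\big)\le C,\qquad\int_{\{u\le-4c\}}(1+|x|)^j\rho_{1(H\le c)}=O(h^\infty)\quad\text{for all }j.\tag{3.5}$$

We discard contributions from $\{u\le -4c\}$ without further comment.

Let $\chi_0\in C_c^\infty(\Omega_1)$ equal $1$ on $\{u\ge-5c\}$. Put $\chi_\eta=\chi_0\,\chi(q/\eta)$, where $\chi$ is smooth, zero on $[0,1]$ and one on $[2,\infty)$.

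**3.2 LEMMA (Small energy scales give a divergence).** *Let $|y|\le1/\delta_1$.*

*(a) Let $g$ be a piece of scale $\delta\le\delta_1$, and let $h^{1/2}\le\eta\le h^{1/10}$. Then $\chi_\eta[\Phi_g]={\rm div}\,\mathbf F+R$, where $\mathbf F$ and $R$ are supported in ${\rm supp}\,\chi_\eta$ and*

$$\mathbf F\prec\frac{m\delta}q\Big(1+\frac\delta{q^2}+\frac rq\Big),\qquad R\prec m\Big(\frac{\delta^2}{q^4}+\frac{r^2}{q^2}+(\delta^2+h)w\Big).\tag{3.6}$$

*(b) For $\theta\le\delta\le\delta_1$ one has $[\Phi_{f_\lambda-f_\lambda^\delta}]={\rm div}\,\mathbf F+R$ with*

$$\|\mathbf F\|_1+\|\mathbf F\|_2\prec m\delta,\qquad\|R\|_1\prec h^{0.94},\qquad\|R\|_{4/3}\prec h^{0.82}.$$

*Both statements also hold for $\Phi^0$.*

*Proof:* (a) Let $\mathbf Y=\nabla U/q^2$. For functions $a(x)$ and $\Phi(E,x)$ the chain rule gives

$$a[\partial_E\Phi]={\rm div}(a\mathbf Y[\Phi])-{\rm div}(a\mathbf Y)[\Phi]-a\mathbf Y\cdot[\nabla_x\Phi].$$

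We have $\Phi_g=\delta^2\partial_E^2\Phi$ with $\Phi=\Phi_{g_1}$. Apply the identity twice, and write $a_1={\rm div}(\chi_\eta\mathbf Y)$. With summation over repeated indices,

$$\delta^{-2}\mathbf F=\mathbf Y\big(\chi_\eta[\partial_E\Phi]-a_1[\Phi]-\chi_\eta\mathbf Y\cdot[\nabla_x\Phi]\big),$$

$$\delta^{-2}R={\rm div}(a_1\mathbf Y)[\Phi]+\big(a_1Y_j+{\rm div}(\chi_\eta Y_j\mathbf Y)\big)[\partial_{x_j}\Phi]+\chi_\eta Y_iY_j[\partial_{x_i}\partial_{x_j}\Phi].$$

By Lemma 2.1, $\nabla\mathbf Y\prec q^{-2}$, $\nabla^2\mathbf Y\prec q^{-3}+wq^{-2}$, and $\nabla^j\chi_\eta\prec q^{-j}$ for $j\le2$. Now insert (3.1) and (3.2). Since $\delta r=h$ and $w$ is bounded where $q$ is small, (3.6) follows.

(b) Apply (a) to each piece, with $\eta=\sqrt\delta+r$ at the scale of that piece. Put $(1-\chi_\eta)[\Phi_g]$ into $R$. On $\Omega_1$ we have $\|w\|_1\prec1$ and $\|w\|_{4/3}\le Ch^{-1/4}$. The area bound of Lemma 2.1 then gives

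$$\|\mathbf F\|_2\prec m\delta,\qquad\|R\|_1\prec m\eta^2,\qquad\|R\|_{4/3}\prec m\eta^{3/2}+h .$$

For $\delta\le\delta_0$ use $m\prec h^{1/2}$ and $\eta\prec h^{0.22}$. For $\delta_0\le\delta\le\delta_1$ use $m,\eta^2\le Ch^{0.47}$. Sum over the pieces.

For $\Phi^0$ the proof is the same, with $\nabla_x\Phi^0=0$. **Q.E.D.**

We turn to the large energy scales. Put $t_k=2\pi k/\beta$ for $k\in\mathbb Z$. Given $\delta$, let $t_*=h^{-\epsilon/2}/\delta$ and $\Xi(p)=-\int(f_\lambda^\delta)'(E)e^{pE}dE$. Then $\Xi(0)=1$, and for $0\le{\rm Re}\,p\le1$,

$$|\Xi(p)|+\delta^{-1}|\Xi'(p)|\le C_j(1+\delta|p|)^{-j}\quad\text{for all }j.$$

Define

$$\omega_\delta=\sum_{0<|t_k|\le t_*}\alpha_kA_ke^{it_ku},\qquad\alpha_k=\frac{c_k\Xi(it_k)}{\pi it_k},\qquad A_k=1_\Omega J_0(k\Lambda/b^2).$$

For $\delta\ge\delta_0$ we have $t_*<1/\beta$, and the sum is empty. For $\delta=\delta_2$ we write $\omega=\omega_{\delta_2}$. In that case the terms of the sum satisfy

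$$\sum|\alpha_k|\prec h^{1/2},\qquad|t_k|\prec h^{-0.56},\qquad|k|/b^2\le ht_*^2\prec h^{-0.12}.\tag{3.7}$$

**3.3 LEMMA (The Bessel factor).** *For $\delta\in\{\delta_0,\delta_2\}$ one has, on $\Omega_1$,*

$$\rho_{f_\lambda^\delta}-\sigma-\frac\lambda\pi1_\Omega-\omega_\delta\prec h^{5/2}\delta^{-3}+h^{1/2}\,1(|u|\le C\delta_0).\tag{3.8}$$

*The same holds for $\rho^0$ with $A_k$ replaced by $1_\Omega$. For $g=f_*^{\delta_1}$ one has $\rho_g-\rho_g^0\prec h^{1.53}$.*

*Proof:* Let $\Pi(a)=\frac\beta{2\pi}\sum_{n,s}(a-\varepsilon_{ns})_+$. It vanishes for $a\le-C\beta$. For $a\ge C\beta$, summing the arithmetic series and expanding the periodic part gives

$$\Pi(a)=\frac{a^2}{2\pi}+\frac{3\gamma^2-1}{24\pi}\beta^2-\sum_{k\ne0}\frac{c_k}{\pi t_k^2}e^{it_ka}.\tag{3.9}$$

Since $\rho^0_g=-\int g'(E)\Pi'(U+E)\,dE$, this proves the frozen version of (3.8). Replacing $U$ by $u$, here and below, is harmless by Lemma 2.1 and (3.7).

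Next consider the linear potential. Measure lengths in units of $h$ and use the Landau gauge. The operator becomes a direct integral of oscillators of frequency $\beta$ centered at $y_0\in\mathbb R$, with energy shift $-hqy_0+h^2q^2/(2\beta^2)$. Use Mehler's formula and integrate against $\beta\,dy_0/2\pi$. For $g(E)=e^{-pE}$ with ${\rm Re}\,p>0$ this gives $\rho^1_g=e^{pU}Z(p)e^{\Theta(p)}$, where

$$Z(p)=\frac{\beta\cosh(\gamma\beta p/2)}{2\pi\sinh(\beta p/2)},\qquad\Theta(p)=\frac{h^2q^2}{2\beta^2}\Big(\frac{\beta p^2}2\coth\frac{\beta p}2-p\Big).$$

The choice $p=h^{-1/4}$ shows that the left tail contributes $O(h^\infty)$ to $\rho^1$. Summing (3.3) over scales, we find that $\rho_g-\rho^1_g\prec h^{5/2}\delta^{-3}$ for $g=f^\delta_\lambda$. For $g=f_*^{\delta_1}$ the bound is $h^2/\delta_1=h^{1.53}$.

It remains to evaluate

$$\rho^1_g-\rho^0_g=\frac1{2\pi i}\int_{{\rm Re}\,p=1}\mathcal Lg(p)\,e^{pU}Z(p)\big(e^{\Theta(p)}-1\big)dp,\qquad\mathcal Lg(p)=\int g(E)e^{pE}dE .$$

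Both $Z$ and $Ze^\Theta$ are Laplace transforms of positive measures. On this line they are bounded by their values at $p=1$. Hence the region $|p|\ge t_*/2$ contributes $O(h^\infty)$. Divide the line into the segments $|{\rm Im}\,p-t_k|\le\pi/\beta$.

On the segment $k=0$, for $|p|\le t_*$, we have $|Z(e^\Theta-1)|\le Ch^2|p|^2$. For $g=f_*^{\delta_1}$ only this segment matters, and $|\mathcal Lg|\le C|p|^{-2}$. The integral is $\prec h^2/\delta_1$, which proves the last assertion. For $g=f_\lambda^\delta$ we have $\mathcal Lg=\Xi/p$, and the segment contributes $O(h^2t_*^2)$.

Now let $0<|t_k|\le t_*$ and $p=it_k+z$. Put $\bar a_k=h^2t_k^2/\beta^2$ and $a_k=q^2\bar a_k/2$. Then $\beta\bar a_k\le h^2t_*^3\le1$, and on the segment

$$Z=\frac{c_k}{\pi z}+O(\beta),\qquad\Theta=-\frac{a_k}z+O(\beta\bar a_k),\qquad\mathcal Lg=\frac{\Xi(it_k)}{it_k}+O\Big(\frac{|z|}{t_k^2}\Big).$$

Since ${\rm Re}\,z>0$, we have $|e^{-a_k/z}|\le1$ and $|e^{-a_k/z}-1|\le a_k/|z|$. We keep the leading terms and extend the $z$-integral to the whole line. The error is $\prec\beta\bar a_k/|t_k|$, and its sum over $k$ is $\prec h^2t_*^2\prec h^{5/2}\delta^{-3}$.

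Expansion in powers of $1/z$ gives

$$\frac1{2\pi i}\int_{{\rm Re}\,z=1}e^{zU}\big(e^{-a_k/z}-1\big)\frac{dz}z=1(U>0)\big(J_0(2\sqrt{a_kU})-1\big).$$

When $U$ is replaced by $u$, the argument of $J_0$ becomes $|k|\Lambda/b^2$. Adding these terms to the frozen formula proves (3.8). **Q.E.D.**

## IV. THE EIGENVALUE SUM, THE DIRECT ENERGY AND THE EXCHANGE ENERGY

**4.1 PROPOSITION (Number and sum of eigenvalues).** *One has $\int\rho_{1(|H|\le2\theta)}\le C\theta$, and there is $|\lambda|\le\theta$ with $\int\rho_{f_\lambda}=1$. Both statements also hold in the frozen model. Moreover,*

$$\tau(HP)=-\int\Pi(u)+O_\prec(h^{1.528}).\tag{4.1}$$

*Proof:* Lemmas 3.2(b) and 3.3 with $\delta=\delta_0$ give, in both models,

$$\int\rho_{f_\lambda}=1+\lambda|\Omega|/\pi+O_\prec(h^{0.94}).$$

The first two claims follow from $1(|E|\le2\theta)\le f_{3\theta}-f_{-3\theta}$ and from continuity in $\lambda$.

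We may therefore replace $\min(E,0)$ by $f_*(E)$ in both models, at a cost $O(\theta^2)$. Lemma 3.3 handles $f_*^{\delta_1}$. What remains is a sum of terms $\delta\int(\rho_g-\rho^0_g)$, with $g$ a piece of scale $\delta\in[\theta,\delta_1]$.

For such a term take $\eta=(\delta^4/h)^{1/5}$. Estimate $\int\chi_\eta\rho_g$ and $\int\chi_\eta\rho_g^0$ separately by (3.6). On $\{q\le2\eta\}$ use the last bound in (3.1). The result is

$$\delta\int(\rho_g-\rho_g^0)\prec\delta m(\delta^2\eta^{-2}+r^2)+m\eta^2(\eta r+r^2)=2m\delta^{7/5}h^{2/5}+mr^2(\delta+\eta^2).$$

The first term is at most $C\delta_1^{12/5}h^{2/5}=Ch^{1.528}$. The second is at most $Ch^{1.69}$. **Q.E.D.**

Let $D_\kappa$ be defined like $D$, with the kernel $Y_\kappa(x)=e^{-\kappa|x|}/|x|$. Its Fourier transform is $2\pi(|\xi|^2+\kappa^2)^{-1/2}$, and

$$0\le|\xi|^{-1}-(|\xi|^2+\kappa^2)^{-1/2}\le\kappa|\xi|^{-2}.$$

Combine this with the Hardy-Littlewood-Sobolev inequality $D(R)\le C\|R\|_{4/3}^2$. For $\zeta={\rm div}\,\mathbf F+R$ we get

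$$0\le D_\kappa(\zeta)\le\frac\pi\kappa\|\zeta\|_2^2,\qquad0\le D(\zeta)-D_\kappa(\zeta)\le C\kappa\|\mathbf F\|_2^2+C\|R\|^2_{4/3}.\tag{4.2}$$

We also use the following bound, valid for $|t|\ge1$ and $A$ supported in $\overline\Omega$:

$$\Big|\int Ae^{itu}\Big|\le C|t|^{-1/2}\big(\|A\|_\infty+\|A\|_{BV}\big).\tag{4.3}$$

To prove it, cut out the set $|\nabla u|\le|t|^{-1/2}$, whose area is $O(1/|t|)$, and integrate by parts once along $\nabla u/|\nabla u|^2$.

From now on $\kappa=1/\delta_1$. Put

$$I=\frac1\pi\sum_{k\ne0}\frac{c_k^2}{|t_k|^3}\int_\Omega\frac{A_k^2}{|\nabla u|},$$

and let $I^0$ be the same sum with $A_k=1_\Omega$. Both are $O(\beta^3)$, and

$$I^0-I=h^{3/2}\mathcal G(b).\tag{4.4}$$

**4.2 PROPOSITION (Direct energy).** *Let $\zeta=\rho_{f_\lambda}-\sigma$. Then $\|\zeta\|_2\prec h^{1/2}$ and $D(\zeta-\omega)\prec h^{1.56}$. Both $D(\zeta)$ and $D_\kappa(\zeta)$ equal $I+O_\prec(h^{1.53})$. The same holds in the frozen model with $A_k=1_\Omega$ and $I^0$.*

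*Proof:* Lemmas 3.1-3.3 with $\delta=\delta_0$ give the $L^2$ bound. They also give $\zeta={\rm div}\,\mathbf F+R$ with $\|\mathbf F\|_2\prec h$ and $\|R\|_{4/3}\prec h^{0.78}$. By (4.2), $D(\zeta)-D_\kappa(\zeta)\prec h^{1.53}$.

With $\delta=\delta_2$ the same lemmas represent $\zeta-\omega$ in this form, now with $\|\mathbf F\|_2\prec h^{1/2}\delta_2$. Also $\|\zeta-\omega\|_2\prec h^{1/2}$. Using (4.2) with $1/\delta_2$ in place of $\kappa$ gives $D(\zeta-\omega)\prec h^{1.56}$. Since $I\prec h^{3/2}$, the Schwarz inequality reduces the proof to showing $D_\kappa(\omega)=I+O_\prec(h^{1.53})$.

The function $\sqrt u\,|\nabla u|$ lies in $W^{1,1}(\Omega)$, so $\|A_k\|_{BV}\prec h^{-0.12}$ by (3.7). Put $S_k=2\pi(t_k^2|\nabla u|^2+\kappa^2)^{-1/2}$. Freezing $A_k$ and linearizing $u$ in the convolution gives

$$\big\|Y_\kappa*(A_ke^{it_ku})-S_kA_ke^{it_ku}\big\|_{L^1(\Omega)}\prec h^{-0.12}\kappa^{-2}+|t_k|\kappa^{-3}\prec h^{0.82}.$$

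Hence

$$D_\kappa(\omega)=\frac12\sum_{k,l}\alpha_k\bar\alpha_l\int S_kA_kA_le^{i(t_k-t_l)u}+O_\prec(h^{1.82}).$$

We have $S_k\le2\pi/\kappa$ and $|\nabla S_k|\le C|t_k|\kappa^{-2}|\nabla^2u|$. So the supremum and the $BV$ norm of $S_kA_kA_l$ are $\prec h^{0.35}$. By (4.3) the terms with $k\ne l$ sum to $O_\prec(h\cdot h^{0.35}\cdot h^{0.25})$.

In the terms with $k=l$ we replace $S_k$ by $2\pi/(|t_k||\nabla u|)$. By (ND) this changes the integral by $O(\kappa/t_k^2)$. The total change is $O(\kappa\beta^4)\prec h^{1.53}$.

Finally we replace $\Xi$ by $1$ and restore the omitted values of $k$. This costs

$$C\sum_{k\neq0}|t_k|^{-3}\min(1,\delta_2|t_k|)\le C\delta_2\beta^2\prec h^{1.56}.$$

What remains is $I$. **Q.E.D.**

Define the exchange form by

$$X(A,A')=\frac{h^4}2\iint\frac{{\rm tr}\,A(x,x')A'(x',x)}{|x-x'|}\,dx\,dx',\qquad X(A)=X(A,A).$$

**4.3 PROPOSITION (Exchange energy).** $X(f_0(H))=hE^{\rm D}+O_\prec(h^{1.53})$.

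*Proof:* Write $\Phi(x,y)$ for $[\Phi_{f_0}](x)$, so that

$$X(f_0(H))=\frac h2\sum_s\iint|\Phi(x,y)|^2|y|^{-1}dy\,dx .$$

We have $|\Phi(x,y)|^2\le C\Phi(x,0)$. Since $f_0^2\le f_0$, also $\int|\Phi(x,y)|^2dy\le\Phi(x,0)$. By (3.5) only $x\in\Omega_1$ matters.

The kernel of $1(-\frac12\Delta<a)$ is

$$\mathcal J(a,y)=\frac1{2\pi}\int_0^{a_+}J_0(\sqrt{2E}\,|y|)\,dE=\frac{\sqrt{2a_+}}{2\pi|y|}J_1(\sqrt{2a_+}\,|y|).$$

For bounded $a$ it satisfies $|\mathcal J|\le C(1+|y|)^{-3/2}$ and $|\partial_a\mathcal J|\le C$. For $a\ne0$ also $|\partial_a^2\mathcal J|\le C|y|^2$.

Take $a=U(x)-\gamma\beta s$ and $|y|\le L=h^{-0.27}$. Write $\Phi=\mathcal J+R_1+R_2$ with $R_2=[\Phi_{f_0-f_0^{\delta_1}}]\prec\delta_1$. We claim that

$$R_1\prec h^{0.53}+h^{0.94}|y|^2+\delta_11(|u|\le C\delta_1).\tag{4.5}$$

There are three contributions to $R_1$.

1. Freezing the potential costs $O_\prec(h/\delta_1)$, by (3.1).
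2. Next we remove the magnetic field. The two heat kernels are
$$\frac\beta{4\pi\sinh(\beta p/2)}\exp\Big(-\frac{\beta|y|^2}4\coth\frac{\beta p}2\Big)\qquad\text{and}\qquad\frac1{2\pi p}e^{-|y|^2/2p}.$$
On ${\rm Re}\,p=1$ both are bounded and both exponents have nonpositive real part. For $|p|\le1/\beta$ they differ by $O(\beta^2(|p|+|y|^2))$. Laplace inversion, as in Lemma 3.3, gives the cost $O_\prec(h/\delta_1+h|y|^2)$.
3. The resulting kernel is $-\int(f_0^{\delta_1})'(E)\mathcal J(a+E,y)\,dE$, and the weight is even. It differs from $\mathcal J$ by $O(\delta_1^2|y|^2)$ if $|a|>2\delta_1$, and by $O(\delta_1)$ otherwise.

This proves (4.5). In particular $R_1+R_2\prec h^{0.4}$.

Now integrate over $x\in\Omega_1$ and $|y|\le L$ with weight $|y|^{-1}$. The term $|R_1+R_2|^2$ contributes $O_\prec(h^{0.8}L)$. By (4.5), $\mathcal JR_1$ contributes $O_\prec(h^{0.53}+h^{0.94}L^{3/2})$. Since $\mathcal J$ is uniformly Lipschitz in $x$, Lemma 3.2(b) shows that $\mathcal JR_2$ contributes $O_\prec(h^{0.94}L)$. All of these are $\prec h^{0.53}$.

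For $|y|>L$ we use $\int\mathcal J^2dy=\mathcal J(a,0)$ to get

$$\int_{|y|>L}|\Phi|^2dy\le\Phi(x,0)-\int_{|y|\le L}|\Phi|^2dy\prec L^{-1}+h^{0.4}L^{1/2}\prec h^{0.265}.$$

With the weight $|y|^{-1}$, the tails of $|\Phi|^2$ and $\mathcal J^2$ are therefore $\prec h^{0.535}$.

Finally, $\int_0^\infty J_1(t)^2t^{-2}dt=4/(3\pi)$ gives

$$\frac12\int\mathcal J^2|y|^{-1}dy=\frac{(2a_+)^{3/2}}{3\pi^2}.$$

In the sum over $s$ the shifts $\gamma\beta s$ cancel up to $O(\beta^{3/2})$. With $u_+=\pi\sigma$, integration over $x$ gives $E^{\rm D}$. **Q.E.D.**

## V. A CORRELATION INEQUALITY

As in [7,8] and in Lemma 5.4 of [1], we use a Fefferman-de la Llave representation [17]. Let $\chi_{\ell,z}$ be the characteristic function of the disc of radius $\ell$ about $z$. By scaling,

$$|x-x'|^{-1}={\rm const.}\int_0^\infty\frac{d\ell}{\ell^4}\int\chi_{\ell,z}(x)\chi_{\ell,z}(x')\,dz .\tag{5.1}$$

Let $D_{(\ell)}$ and $X_{(\ell)}$ be the forms $D$ and $X$ with the inner integral of (5.1) as kernel.

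If $0\le A\le1$ and $\rho_A\le C$, then $\int\chi_{\ell,z}A\chi_{\ell,z}\,dz\le C\ell^2\min(1,\ell^2h^{-2})$ as an operator. Integration in $\ell$ gives

$$|X(A,A')|\le Ch\,\tau|A'| .\tag{5.2}$$

With Propositions 4.1 and 4.3 this shows that, for $|\lambda|\le\theta$,

$$X(P)=hE^{\rm D}+O_\prec(h^{1.53}),\qquad X(f_\lambda(H))=hE^{\rm D}+O_\prec(h^{1.53}).\tag{5.3}$$

The next proof uses the particle-hole decomposition familiar from work on the correlation energy, e.g. [9].

**5.1 THEOREM (Lower bound on the repulsion).** *Let $\Psi$ be a normalized $N$-fermion state of finite kinetic energy, with one-particle density matrix $\Gamma$. Put $K=\tau(H(\Gamma-P))\ge0$ and $M=\theta^{3/2}+\theta^{-1/2}K$. Then $\|\rho_\Gamma-\rho_P\|_2^2\le CM$, and*

$$h^4\Big\langle\sum_{i<j}|x_i-x_j|^{-1}\Big\rangle_\Psi\ge D(\rho_\Gamma)-X(P)-C|\log h|\,\big(h^{1.53}+h^{0.47}M\big).\tag{5.4}$$

*Proof: Step 1 (few excitations).* Let $Q=1-P$, $\Gamma_+=Q\Gamma Q$ and $\Gamma_-=P(1-\Gamma)P$. Then $K=\tau(|H|(\Gamma_++\Gamma_-))$. By Proposition 4.1,

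$$\tau(\Gamma_++\Gamma_-)\le C\theta+K/\theta\le C\theta^{-1/2}M .$$

Call the states with $|H|\le\theta^{1/2}$ near and the others far, and split $Q=Q^{\rm n}+Q^{\rm f}$ accordingly. By (3.1) and (3.5), the near projection has density and normalized trace $O(\theta^{1/2})$. The far parts of $\Gamma_\pm$ have normalized trace at most $M$.

Write $P\Gamma Q=P\Gamma Q^{\rm f}-P(1-\Gamma)Q^{\rm n}$ and apply the Schwarz inequality for Hilbert-Schmidt norms. This gives $\tau|P\Gamma Q|\le CM^{1/2}$, so

$$\tau|\Gamma-P|\le C(\theta^{-1/2}M+M^{1/2}).\tag{5.5}$$

Let $\mathsf a_x$ annihilate $Q(\cdot,x)$ and let $\mathsf c_x$ create $P(\cdot,x)$, with spin indices suppressed. These operators anticommute. Hence $\mathsf c_{x'}\mathsf a_x=-\mathsf a^{\rm n}_x\mathsf c_{x'}+\mathsf c_{x'}\mathsf a_x^{\rm f}$, where $\|\mathsf a_x^{\rm n}\|^2\le Ch^{-2}\theta^{1/2}$ and $\|\mathsf c_{x'}\|^2\le Ch^{-2}$. For every $\xi$ it follows that

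$$h^4\int\|\mathsf c_{x+\xi}\mathsf a_x\Psi\|^2dx\le C\theta^{1/2}\tau(\Gamma_-)+C\tau(Q^{\rm f}\Gamma)\le CM .\tag{5.6}$$

With $\xi=0$ this bounds $\|\rho_{P\Gamma Q}\|_2^2$ by $CM$.

The density of $\Gamma_\pm$ is at most twice the sum of the densities of its near and far parts. For the near part, $\int\rho^2\le C\theta^{1/2}\tau(\Gamma_\pm)\le CM$. For the far part we use the magnetic Lieb-Thirring inequality [18]:

$$\int\rho_A^2\le C\tau\big(h^2(i\nabla-\mathbf A)^2A\big)\qquad\text{for }0\le A\le1,$$

with $C$ independent of $\mathbf A$. Since $h^2(i\nabla-\mathbf A)^2\le2|H|+C$, the right side is at most $CM$. This proves $\|\rho_\Gamma-\rho_P\|_2^2\le CM$.

*Step 2 (one disc).* Write $\widehat A=\sum_jA_j$ and $\chi=\chi_{\ell,z}$. Put

$$\mathsf n_+=\widehat{Q\chi Q},\qquad\mathsf n_-={\rm Tr}P\chi-\widehat{P\chi P},\qquad\mathsf d=\mathsf n_+-\mathsf n_-,\qquad\mathsf b=\widehat{P\chi Q}.$$

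The operators $\mathsf n_\pm$ are nonnegative and commute. Let $\mathsf Z=\widehat\chi-{\rm Tr}P\chi=\mathsf d+\mathsf b+\mathsf b^*$. For $0<\alpha\le1$ the Schwarz inequality gives

$$\begin{aligned}\mathsf Z^2&=\mathsf d^2+\mathsf b\mathsf b^*+\mathsf b^*\mathsf b+2{\rm Re}\big(\mathsf b^2+2\mathsf d\mathsf b+[\mathsf b,\mathsf d]\big)\\&\ge(1-\alpha)(\mathsf d^2+\mathsf b\mathsf b^*)+2{\rm Re}[\mathsf b,\mathsf d]-5\alpha^{-1}\mathsf b^*\mathsf b .\end{aligned}$$

Dropping the nonnegative particle-particle and hole-hole terms gives

$$\mathsf n_+^2\ge\widehat{(Q\chi Q)^2},\qquad\mathsf n_-^2\ge{\rm Tr}(P\chi P)^2-\widehat{(P\chi P)^2}.$$

Also $\mathsf b\mathsf b^*\ge[\mathsf b,\mathsf b^*]$. Put $S=\chi(Q-P)\chi=\chi^2-2\chi P\chi$. Using $[\widehat A,\widehat{A'}]=\widehat{[A,A']}$ we obtain

$$\mathsf d^2+\mathsf b\mathsf b^*\ge\mathsf Y-2\mathsf n_+\mathsf n_-,\qquad\mathsf Y={\rm Tr}(P\chi P\chi)+\widehat{QSQ}+\widehat{PSP},\qquad[\mathsf b,\mathsf d]=\widehat{PSQ}.$$

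The four blocks of $S$ now combine, and

$$\mathsf Z^2-\widehat{\chi^2}\ge{\rm Tr}(P\chi P\chi)-2\widehat{\chi P\chi}-\alpha\mathsf Y-2\mathsf n_+\mathsf n_--5\alpha^{-1}\mathsf b^*\mathsf b .\tag{5.7}$$

Since $S\le\chi^2$, we have $h^4\int\langle\mathsf Y\rangle dz\le C\ell^2h^2$. Moreover

$$\langle\mathsf n_+\mathsf n_-\rangle=\iint\chi(x)\chi(x')\|\mathsf c_{x'}\mathsf a_x\Psi\|^2dx\,dx',\qquad\mathsf b=\int\chi(x)\,\mathsf c_x\mathsf a_x\,dx .$$

By (5.6), $h^4\int\langle\mathsf n_+\mathsf n_-+\mathsf b^*\mathsf b\rangle dz\le C\ell^4M$. By Step 1, $h^4\int\langle\mathsf Z\rangle^2dz\le C\ell^4M$.

*Step 3 (integration).* The repulsion at scale $\ell$ is

$$\mathcal W_\ell=\tfrac12h^4\int\big\langle(\widehat\chi)^2-\widehat{\chi^2}\big\rangle dz ,$$

and $\langle(\widehat\chi)^2\rangle=\langle\widehat\chi\rangle^2+\langle\mathsf Z^2\rangle-\langle\mathsf Z\rangle^2$. We claim that

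$$\mathcal W_\ell\ge D_{(\ell)}(\rho_\Gamma)+X_{(\ell)}(P)-2X_{(\ell)}(P,\Gamma)-C\times\begin{cases}\ell^4(1+M),&\ell<h^2,\\ \ell^3(h^2/\delta_1+\delta_1M),&h^2\le\ell\le\delta_1,\\ \ell^2h^2,&\ell>\delta_1.\end{cases}$$

In the first range use $\mathcal W_\ell\ge0$, $X_{(\ell)}(P,\Gamma)\ge0$, $X_{(\ell)}(P)\le D_{(\ell)}(\rho_P)$ and the $L^2$ bound. In the second use (5.7) with $\alpha=\ell/\delta_1$. In the third use the positivity of the variance of $\mathsf Z$, together with $X_{(\ell)}(P,\Gamma)\ge0$ and $X_{(\ell)}(P)\le C\ell^2h^2$.

Integrate according to (5.1). Since $X(P)-2X(P,\Gamma)=-X(P)-2X(P,\Gamma-P)$, the bounds (5.2) and (5.5) give (5.4). **Q.E.D.**

## VI. THE CORRECTIONS TO MTF THEORY

Choose $\lambda$ as in Proposition 4.1. Write $f=f_\lambda$ and $\zeta=\rho_f-\sigma$, and put

$$e_1=e_0-\int\Pi(u).$$

### 6.1 THE UPPER BOUND

Lieb's variational principle [19] says that, for a repulsive interaction, the ground state energy is at most the Hartree-Fock energy of any $0\le\Gamma\le1$ with ${\rm Tr}\,\Gamma=N$. With $\Gamma=f(H)$ and (2.1) it gives

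$$e^{\rm Q}\le e_0+\tau\big((T-u)f(H)\big)+D(\zeta)-X(f(H)).$$

By Lemma 2.1, (3.5) and the polynomial bound on $v$, replacing $u$ by $U$ costs $O_\prec(h^2)$. By Proposition 4.1, $\tau(Hf(H))=\tau(HP)+O(\theta^2)$. Now (4.1), Proposition 4.2 and (5.3) yield

$$e^{\rm Q}\le e_1+I-hE^{\rm D}+O_\prec(h^{1.528}).\tag{6.1}$$

### 6.2 THE LOWER BOUND

Let $\Gamma$ belong to a ground state, and put $\zeta'=\rho_\Gamma-\rho_f$. By (3.1) and Proposition 4.1, $\|\rho_f-\rho_P\|_2^2\le C\delta_0\theta$. Theorem 5.1 then gives $\|\zeta'\|_2^2\le CM$. By (4.2),

$$D(\rho_\Gamma-\sigma)\ge D_\kappa(\zeta+\zeta')\ge D_\kappa(\zeta)+D_\kappa(\zeta')-2\pi\kappa^{-1}\|\zeta\|_2\|\zeta'\|_2 .$$

The last term is $\prec h^{0.97}M^{1/2}\le h^{1.53}+h^{0.41}M$. Note that $h^{0.41}M=h^{1.58}+h^{0.02}K$.

By Lemma 2.1, $\tau((T-u)\Gamma)\ge\tau(HP)+K-O_\prec(h^2)$. Insert these bounds and (5.4) in (2.1). For small $\epsilon$ and $h$, the errors proportional to $K$ total at most $K/2$. Therefore

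$$e^{\rm Q}\ge e_1+I-hE^{\rm D}+\tfrac12K+D_\kappa(\zeta')-O_\prec(h^{1.528}).$$

Together with (6.1) and Proposition 4.2 this proves

$$e^{\rm Q}=e_1+I-hE^{\rm D}+O_\prec(h^{1.528}),\qquad D_\kappa(N^{-1}\rho^{\rm Q}-\sigma-\omega)\prec h^{1.528}.\tag{6.2}$$

### 6.3 THE MTF ENERGY

Put $\tau^0=\frac\beta{2\pi}\sum_{n,s}\int dx$ and $H^0=\varepsilon_{ns}-U(x)$. By the definition of $j_B$ and (2.1), $e^{\rm MTF}$ is the minimum of

$$e_0+\tau^0\big((\varepsilon_{ns}-u)\Gamma^0\big)+D(\rho-\sigma),\qquad\rho=\frac\beta{2\pi}\sum_{n,s}\Gamma^0_{ns},$$

over filling factors $0\le\Gamma^0_{ns}(x)\le1$ with $\int\rho=1$.

Now take for $\lambda$ the value belonging to the frozen model. The trial state $f(H^0)$ gives $e^{\rm MTF}\le e_1+I^0+O_\prec(h^{1.53})$, as in Section 6.1.

For the converse let $\zeta^0=\rho^0_f-\sigma$ and $\varphi=Y_\kappa*\zeta^0$. Since $|\Pi'(a)-a_+/\pi|\le C\beta$, we have $\|\zeta^0\|_\infty\prec h^{1/2}$. Hence $\varphi\prec h^{0.97}$, and so $|\varphi|\le\theta$. For any admissible $\Gamma^0$,

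$$D(\rho-\sigma)\ge D_\kappa(\zeta^0)+\int\varphi\,(\rho-\rho^0_f)+D_\kappa(\rho-\rho^0_f).$$

Moreover

$$\tau^0\big((H^0+\varphi)(\Gamma^0-f(H^0))\big)\ge-C\theta^2 .$$

Indeed, the integrand is nonnegative where $|H^0|>2\theta$, and the remaining set has $\tau^0$-measure $O(\theta)$. Let $\omega^0$ be the frozen version of $\omega$. We conclude that

$$e^{\rm MTF}=e_1+I^0+O_\prec(h^{1.53}),\qquad D_\kappa(N^{-1}\rho^{\rm MTF}-\sigma-\omega^0)\prec h^{1.53}.\tag{6.3}$$

### 6.4 PROOFS OF THE MAIN RESULTS

*Proof of Theorem 1.1:* Subtract (6.3) from (6.2) and use (4.4). For sufficiently small $\epsilon$,

$$e^{\rm Q}-e^{\rm MTF}=-hE^{\rm D}-h^{3/2}\mathcal G(b)+O(h^{1.52}).$$

Multiplication by $N^2$ gives (1.4). **Q.E.D.**

*Proof of Theorem 1.2:* Here $h^{1/2+\epsilon}\le\beta\le h^{1/2-\epsilon}$. The function $\psi_k=\psi\sin(t_ku)$ satisfies

$$\int(|\xi|^2+\kappa^2)^{1/2}|\hat\psi_k(\xi)|^2d\xi\le C/\beta .$$

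By (6.2) and the Schwarz inequality, the left side of (1.5) equals $\beta^{-1}\int\psi_k\omega$ up to $O_\prec(\beta^{-3/2}h^{0.764})=O_\prec(h^{0.014})$.

By (4.3) and (3.7), the oscillating terms of $\beta^{-1}\int\psi_k\omega$ are $O_\prec(h^{0.13})$. The two remaining terms give the right side of (1.5), because $\Xi(\pm it_k)=1+O_\prec(h^{0.06})$. For small $\epsilon$ the total error is $O(h^{0.01})$. For $\rho^{\rm MTF}$ use (6.3) instead of (6.2). **Q.E.D.**

*Proof of Corollary 1.3:* By (2.1), $E^{\rm TF}=e_0-\int u_+^2/2\pi$. By (3.9) and (4.3),

$$e_1=E^{\rm TF}+\frac{1-3\gamma^2}{24\pi}|\Omega|\beta^2+O(\beta^{5/2}).$$

Insert this and $I=O(\beta^3)$ in (6.2). **Q.E.D.**

## VII. CONCLUSION

For $B\le N^{3/4+\epsilon_0}$ the error of MTF theory has the order $N^{3/2}$ expected in [1], and its leading part is the Dirac exchange energy. The next term shows a crossover inside the regime $B\ll N$ that is invisible at leading order. Within the ranges of Theorems 1.1 and 1.2 there are three cases.

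(i) If $B\ll N^{3/4}$, a cyclotron orbit covers many steps. The harmonics of the MTF staircase are absent from the true density to leading order.

(ii) If $B\sim N^{3/4}$, the $k$-th harmonic is multiplied by $J_0(k\Lambda/b^2)$. The energy is lowered by $N^{5/4}\mathcal G(b)$.

(iii) If $B\gg N^{3/4}$, MTF theory gives the harmonics correctly, and the third term is $o(N^{5/4})$.

## APPENDIX

We verify the nondegeneracy assumption for the usual model of a dot.

**A.1 LEMMA (Parabolic potentials).** *(ND) holds for $v(x)=K_1x_1^2+K_2x_2^2$ with any $K_1,K_2>0$, where $x=(x_1,x_2)$.*

*Proof:* By uniqueness of the minimizer, $u$ is even in each coordinate. Let $\psi=-\partial_1u$ and $\varphi=\psi-2K_1x_1$. Differentiating (1.2) gives $\varphi=-\pi^{-1}(1_\Omega\psi)*|x|^{-1}$. So $\varphi$ is continuous, odd in $x_1$, square integrable, and tends to zero at infinity.

In Fourier space $|\xi|\hat\varphi=-2\widehat{1_\Omega\psi}$. Equivalently $\varphi=k*(\varphi-1_\Omega\psi)$, where

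$$\hat k(\xi)=\frac2{|\xi|+2},\qquad k(x)=\frac1\pi\int_0^\infty\frac{te^{-2t}\,dt}{(t^2+|x|^2)^{3/2}} .$$

The function $k$ is a radial probability density with strictly negative radial derivative. At infinity $k=O(|x|^{-3})$ and $\nabla k=O(|x|^{-4})$.

For $x_1,y_1>0$ put $k^-(x,y)=k(x-y)-k(x-\bar y)>0$, where $\bar y=(-y_1,y_2)$. Then $\int_{y_1>0}k^-dy<1$, and by symmetry $\int_{y_1>0}k^-y_1\,dy=x_1$. Hence

$$\psi(x)=\int_{y_1>0}k^-(x,y)\,1_{\Omega^c}(y)\,\psi(y)\,dy .$$

A negative infimum of $\psi$ on the half plane would be attained, and this identity excludes it. So $\psi\ge0$ there.

Fix a bounded set of points $x$ with $x_1>0$. On a unit disc far out on the positive first axis we have $1_{\Omega^c}\psi\ge1$ and $k^-(x,y)\ge c'x_1$. Thus $-\partial_1u\ge c'x_1$ on that set. The same argument applies to $x_2$.

The origin is therefore the only critical point of $u$. It is the maximum, so it lies in $\Omega$. The Hessian there is diagonal by symmetry, and its entries are negative. **Q.E.D.**
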